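\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Bbf}{\mathbf{B}}
\newcommand{\xbf}{\mathbf{x}}
\newcommand{\ybf}{\mathbf{y}}
\newcommand{\xibf}{{\boldsymbol\xi}}
\newcommand{\inner}[1]{\langle#1\rangle}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator*{\argmax}{arg\,max}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\clip}{clip}
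\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\title{Exact Laws of Optimal Transport Ranks\\ and Rank Regression in Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we show that empirical optimal transport ranks obey an exact law in every dimension. For any $n$ distinct reference points and any absolutely continuous distribution, $n-1$ observations divide the space into $n$ rank cells whose probabilities are uniformly distributed on the simplex, just like univariate spacings. It follows that, for every cost, the expected value of the optimal assignment of a random sample equals the population transport value for a Dirichlet-reweighted reference. The first result gives multivariate prediction regions whose conditional coverage has an exact beta distribution. We use the second to analyse unregularised optimal transport rank regression with normal scores. We prove that its expected empirical risk grows quadratically away from the true regression function, with a universal constant that involves neither the sample size nor the response dimension. No moment, density or symmetry condition on the noise is needed. For a bounded class with metric entropy $H$ that contains the true function, the estimation error is at most of order $\log n\,\sqrt{H/n}$, and the dimension enters only through $H$ and a median radius of the noise. Linear models are thus estimated at the parametric rate, and hierarchical composition models at the minimax rate, up to logarithmic factors.
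\end{abstract}

\section{Introduction}\label{sec:intro}

Rank methods owe much of their appeal to guarantees that hold whatever the distribution of the data. For multivariate data, optimal transport (OT) provides a notion of rank: the observations are matched to fixed reference points at minimal total cost \citep{chern,hallin,debsen}. \citet{yang} and \citet{ding} apply this construction to residuals and obtain robust losses for multivariate-response regression. These losses use the dependence between responses and identify the regression function under asymmetric noise.

Univariate rank theory rests on two exact facts. First, the vector of ranks is a uniformly random permutation. Second, the intervals between consecutive order statistics have the probabilities of uniform spacings. The second fact connects the sample to the population. It underlies tolerance limits \citep{wilks}, Kolmogorov's distribution and the classical formulae for expected rank statistics. OT ranks were designed to inherit the first fact. To our knowledge, no counterpart of the second has been established. Its place has been taken by the convergence of empirical transport maps and potentials, which needs regularity conditions and suffers from the curse of dimensionality \citep{hutter,ghosal,gms}.

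The consequences are visible in regression. For multiple-output composite quantile regression (MCQR) with $d$ responses and $p$ covariates, \citet{yang} bound the estimation error by $(p/n)^{1/4}+n^{-1/d}$, up to logarithms, under sub-Weibull tails. They conjecture that the absence of a root-$n$ rate is an artefact of their proof. For optimal transport rank regression (OTRR), \citet{ding} obtain a Gaussian limit in linear models under stability and curvature conditions, which they verify for entropic ranks. They also obtain nearly minimax rates for deep ReLU networks with entropic ranks. That result needs finite variance and a smooth positive density, and its constants may depend on the density and on $d$. It has remained unclear whether exact OT ranks can be used for regression without a curse of dimensionality.

We show that the second fact holds for OT ranks without change, and we use it to answer this question. Our contributions are as follows.

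\begin{enumerate}[leftmargin=6mm]
\item \textbf{An exact law for OT ranks.} Theorem~\ref{thm:dirichlet} shows that the probabilities of the rank cells have the uniform Dirichlet distribution, for every dimension, cost and reference set. Theorem~\ref{thm:identity} deduces the exact joint law of an observation and its rank, and an exact formula for the expected assignment value. Corollary~\ref{cor:coverage} gives the exact conditional coverage of OT prediction regions.

\item \textbf{Finite-sample Fisher consistency with universal curvature.} Theorem~\ref{thm:curvature} bounds the expected excess empirical risk of normal-scores OTRR from below by the squared $L^2(P)$ distance to the truth. The bound has no remainder and no logarithm. It holds for every noise distribution, including discrete distributions and those with no moments.

\item \textbf{Convergence rates without a curse of dimensionality.} Theorem~\ref{thm:rate} gives an oracle inequality with a universal constant for arbitrary bounded candidate classes. The loss is convex in the fitted values and exactly orthogonally invariant, and it has no tuning parameter.
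\end{enumerate}

Partitions whose probabilities behave like uniform spacings are the statistically equivalent blocks of \citet{tukey}. Tukey builds them by successive cuts along specified functions. The OT partition is not built in this way, since all its boundaries are determined simultaneously by a linear program. In conformal prediction, \citet{thurin} and \citet{klein} calibrate an estimated OT map on a separate sample. \citet{ndiaye} avoids this split, describes the polyhedral partition used here, and proves marginal coverage. The counting step in our proof is a form of the bijection between matching fields and lattice points of a simplex \citep{sz,bz,loho}, and we prove it directly. The regression analysis also draws on the use of log-concavity in the stability theory of OT \citep{dm} and on the coupling method of \citet{marton}.

The paper proceeds as follows. Section~\ref{sec:method} defines the ranks and the estimator. Section~\ref{sec:exact} states the exact laws. Section~\ref{sec:fisher} treats Fisher consistency and invariance, and Section~\ref{sec:rates} gives convergence rates. Section~\ref{sec:conclusion} concludes. All proofs are in the Supplementary Material that follows it.

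We use the following notation. Write $[n]:=\{1,\dots,n\}$ and let $\|\cdot\|$ be the Euclidean norm. The uniform distribution on the simplex of probability vectors in $\RR^n$ is $\Dir_n$. For a vector-valued function, $\|f\|_\infty:=\sup_x\|f(x)\|$. Set $\clip_K(u):=(-K)\vee(u\wedge K)$. The maximal correlation of two laws is $\MC(\mu,\nu):=\sup\EE\inner{X,Y}$, where the supremum is over couplings of $X\sim\mu$ and $Y\sim\nu$. The symbol $\lesssim$ hides a numerical constant only.

\section{Optimal Transport Ranks and Rank Regression}\label{sec:method}

This section introduces the partition generated by OT ranks and then the regression estimator.

\subsection{Motivation: The Rank of a New Observation}\label{sec:cells}

Fix distinct reference points $z_1,\dots,z_n\in\RR^d$ and observations $R_1,\dots,R_{n-1}\in\RR^d$. The rank $\widehat T(r)$ of a further point $r$ is the reference point that it receives when $R_1,\dots,R_{n-1},r$ are optimally assigned to $z_1,\dots,z_n$. For quadratic cost, an optimal assignment maximises the sum of inner products. Let $-p_k$ be the largest such sum obtained by assigning $R_1,\dots,R_{n-1}$ to the reference points other than $z_k$. Then $\widehat T(r)=z_k$ on the cell
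\begin{equation}\label{eq:cells}
\Ccal_k:=\{r:\inner{r,z_k}-p_k>\inner{r,z_l}-p_l\ \text{for all }l\ne k\}.
\end{equation}
When $d=1$, the cells are the intervals cut out by the order statistics. In general they are convex polyhedra. If the observations are i.i.d.\ from an absolutely continuous law $\mu$, exchangeability gives $\EE\mu(\Ccal_k)=1/n$. It does not evidently give more. The partition has $n-1$ parameters fitted to $n-1$ points, so uniform laws of large numbers say nothing about it.

\subsection{Normal-Scores OTRR: Risks and Estimators}

Consider i.i.d.\ observations from the model
\begin{equation}\label{eq:model}
\ybf_i=f_0(\xbf_i)+\xibf_i\in\RR^d,\qquad \xbf_i\sim P,\quad \xibf_i\sim\mu,\quad \xibf_i\text{ independent of }\xbf_i,\quad i\in[n].
\end{equation}
Let $Z_1,\dots,Z_n$ be independent standard Gaussian vectors in $\RR^d$. For $a=(a_1,\dots,a_n)\in(\RR^d)^n$, let $\sigma$ be drawn uniformly from the permutations that maximise $\sum_i\inner{a_i,Z_{\sigma(i)}}$. Define the \emph{normal-scores OT ranks} and the associated loss by
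\[
\widehat T_i(a):=\EE Z_{\sigma(i)},\qquad
\ell_n(a):=\frac1n\sum_{i=1}^n\inner{a_i,\widehat T_i(a)}=\frac1n\,\EE\max_\sigma\sum_{i=1}^n\inner{a_i,Z_{\sigma(i)}}.
\]
For a candidate class $\Fcal_n$, the empirical risk and the estimator are
\begin{equation}\label{eq:estimator}
\Lcal_n(f):=\ell_n\bigl(\ybf_1-f(\xbf_1),\dots,\ybf_n-f(\xbf_n)\bigr),\qquad \widehat f_n\in\argmin_{f\in\Fcal_n}\Lcal_n(f).
\end{equation}
We assume that a measurable minimiser exists. The loss $\ell_n$ is convex and is unchanged by a common shift of the $a_i$. Errors are therefore measured modulo constants, by
\[
d(f,f_0)^2:=\inf_{c\in\RR^d}\EE\|f(\xbf)-f_0(\xbf)-c\|^2.
\]

\begin{remark}[Connection and comparison with earlier estimators]
For $d=1$, the $\widehat T_i$ are expected normal order statistics, and \eqref{eq:estimator} is the estimator of \citet{jaeckel} with Fisher--Yates scores. In general, \eqref{eq:estimator} is the OTRR criterion of \citet{ding} with a Gaussian reference and unregularised ranks. It is also the MCQR criterion of \citet{yang} with $n$ reference points, averaged over the reference sample. One fresh reference sample and one assignment problem give an unbiased stochastic subgradient.
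\end{remark}

\section{Exact Distribution Theory}\label{sec:exact}

The results of this section need no geometry, so we state them for arbitrary scores. A \emph{row} is a vector $c\in\RR^n$, whose entry $c_k$ is the score for assigning the row to \emph{column} $k$. In Section~\ref{sec:cells}, an observation $r$ gives the row $(\inner{r,z_k})_{k\in[n]}$. The assignment value of $n$ rows is
\[
M(c^1,\dots,c^n):=\max_\sigma\sum_{i=1}^nc^i_{\sigma(i)}.
\]
The \emph{prices} of $n-1$ rows form the vector $p\in\RR^n$ for which $-p_k$ is the best total score of an assignment of these rows to $[n]\setminus\{k\}$. A law $\Lambda$ on $\RR^n$ has \emph{no ties} if, under $\Lambda$, the difference $c_k-c_l$ has no atom for any $k\ne l$.

\begin{theorem}[Dirichlet law]\label{thm:dirichlet}
Let $n\ge2$, let $\Lambda$ have no ties, and let $p$ be the prices of $n-1$ i.i.d.\ rows from $\Lambda$. Put
\[
\widehat w_k:=\Lambda\{c:c_k-p_k>c_l-p_l\text{ for all }l\ne k\}.
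\]
Then $(\widehat w_1,\dots,\widehat w_n)\sim\Dir_n$. In particular, for every $d$ and every absolutely continuous $\mu$, the cells \eqref{eq:cells} satisfy $(\mu(\Ccal_1),\dots,\mu(\Ccal_n))\sim\Dir_n$.
\end{theorem}

Theorem~\ref{thm:dirichlet} is a probability integral transform for empirical OT ranks. The random measure $\widehat T_\#\mu$ is an exact pivot. It has the law of the Bayesian bootstrap \citep{rubin} of the reference points, however poorly $\widehat T$ approximates the population rank map.

We next relate empirical assignment to population transport. Suppose that $\Lambda$ has a finite first moment, and let $w$ be a probability vector. Let $\Vcal(\Lambda,w)$ be the supremum of $\EE C_\kappa$ over couplings of a row $C\sim\Lambda$ and a column $\kappa\sim w$. By Kantorovich duality,
\begin{equation}\label{eq:dual}
\Vcal(\Lambda,w)=\inf_{p\in\RR^n}\Bigl\{\int\max_k(c_k-p_k)\,\Lambda(dc)+\inner{w,p}\Bigr\}.
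\end{equation}

\begin{theorem}[Assignment identity]\label{thm:identity}
Let $C^1,\dots,C^n$ be i.i.d.\ from any law $\Lambda$ on $\RR^n$ with a finite first moment, and let $w\sim\Dir_n$. Then
\begin{equation}\label{eq:identity}
\frac1n\,\EE M(C^1,\dots,C^n)=\EE\,\Vcal(\Lambda,w).
\end{equation}
Consequently, the left-hand side is a concave function of $\Lambda$. If $\Lambda$ has no ties, the optimal permutation $\sigma$ and the optimal coupling of $\Lambda$ and $w$ are almost surely unique, and the law of $(C^i,\sigma(i))$ is the average of that coupling over $w$.
\end{theorem}

The identity moves all sampling error from the unknown distribution to the known reference. For example, let $\mu_n$ be the empirical measure of $n$ draws from a law $\mu$ with finite variance. Then the $2$-Wasserstein distance satisfies
\[
\EE W_2^2\Bigl(\mu_n,\frac1n\sum_k\delta_{z_k}\Bigr)=\EE W_2^2\Bigl(\mu,\sum_kw_k\delta_{z_k}\Bigr).
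\]
As a second example, let all scores be independent standard Gumbel variables. Then \eqref{eq:dual} gives $\Vcal(\Lambda,w)=\gamma_{\rm E}-\sum_kw_k\log w_k$, where $\gamma_{\rm E}$ is Euler's constant. Hence $\EE M=n(\gamma_{\rm E}+\sum_{k=2}^nk^{-1})$ exactly.

In regression we apply \eqref{eq:identity} in both directions. Treating the residuals as the i.i.d.\ rows shows that $\EE\Lcal_n(f)$, when finite, is a mixture of \emph{population} OTRR risks with references $\sum_kw_k\delta_{Z_k}$. Treating the Gaussian vectors as the i.i.d.\ rows gives
\begin{equation}\label{eq:transposed}
\ell_n(a)=\EE\,\MC\Bigl(\sum_{i=1}^nw_i\delta_{a_i},\,N(0,I_d)\Bigr),\qquad w\sim\Dir_n.
\end{equation}

Theorem~\ref{thm:dirichlet} also determines the coverage of OT prediction regions. The next result does not require model~\eqref{eq:model}.

\begin{corollary}\label{cor:coverage}
Let $f$ be a fixed predictor, for instance one fitted to separate data, and suppose that $\ybf-f(\xbf)$ is absolutely continuous. Form the cells \eqref{eq:cells} from $n-1$ i.i.d.\ residuals. Let $\pi_j$ be the conditional probability, given these residuals, that a new response lies in $f(\xbf)+\bigcup_{k\le j}\Ccal_k$. Then $(\pi_1,\dots,\pi_{n-1})$ is distributed as the order statistics of $n-1$ uniform variables. In particular, $\pi_j\sim\mathrm{Beta}(j,n-j)$ and
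\[
\PP\Bigl(\max_j|\pi_j-j/n|>t\Bigr)\le2e^{-2(n-1)t^2}\qquad\text{for all }t>0.
\]
\end{corollary}

Ordering the reference points by their norms gives centre-outward regions. The same residuals determine the shape of the regions and calibrate them, and the coverage is as accurate as for a scalar response.

\section{Fisher Consistency and Orthogonal Invariance}\label{sec:fisher}

We now study the expected empirical risk, rather than its population limit. Define
\[
\Delta_n(f):=\EE\{\Lcal_n(f)-\Lcal_n(f_0)\}.
\]
For bounded $f-f_0$, the difference inside the expectation is bounded, so $\Delta_n(f)$ is defined without any moment condition.

\begin{assumption}\label{ass:model}
Model~\eqref{eq:model} holds with $n\ge4$ and $d\ge1$. Some Euclidean ball of radius $s$ has $\mu$-probability at least $1/2$. Every candidate function $f$ satisfies $\|f-f_0\|_\infty\le L$, where $L>0$.
\end{assumption}

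The condition on $\mu$ only names its scale, since every distribution satisfies it for some $s$. The estimator does not use $s$.

\begin{theorem}[Universal curvature]\label{thm:curvature}
The empirical risk is unchanged when the responses and $f$ are multiplied by the same orthogonal matrix. Under Assumption~\ref{ass:model}, there is a numerical constant $c>0$ such that
\begin{equation}\label{eq:curvature}
c\,\frac{d(f,f_0)^2}{s+L}\le\Delta_n(f)\le\sqrt{2\log n}\;d(f,f_0).
\end{equation}
Suppose in addition that the laws of $\xibf+h$ and $\xibf$ are within $L^1$ distance $J\|h\|$ for every $h\in\RR^d$. Then $\Delta_n(f)\le J\sqrt{2\log n}\;d(f,f_0)^2$.
\end{theorem}

The substance of Theorem~\ref{thm:curvature} is the lower bound. An empirical Wasserstein criterion typically has a bias of order $n^{-2/d}$ for $d>4$, and comparison with the population risk gives no information below that level. Inequality~\eqref{eq:curvature} holds at all scales. Its proof combines the concavity in Theorem~\ref{thm:identity} with a Poincar\'e inequality for the Gaussian transport problem in \eqref{eq:transposed}.

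The additional condition is needed only to control approximation error. It is weaker than the density condition of \citet{ding}. Indeed, if $\nabla^2(-\log p_\xibf)\preceq L_2I_d$, the Kullback--Leibler divergences for the shifts $\pm h$ sum to at most $L_2\|h\|^2$. Pinsker's inequality then gives $J=\sqrt{L_2}$.

\section{Theoretical Analysis for General Candidate Classes}\label{sec:rates}

The empirical risk is not an average of independent terms, and one observation can alter many ranks. Its increments nevertheless concentrate almost as an average would.

\begin{proposition}\label{prop:concentration}
Under Assumption~\ref{ass:model}, for each $f$ and each $t\ge1$, with probability at least $1-2e^{-t}$,
\[
|\Lcal_n(f)-\Lcal_n(f_0)-\Delta_n(f)|\lesssim\log n\,\Bigl\{d(f,f_0)\sqrt{\frac tn}+\frac{Lt}n\Bigr\}.
\]
\end{proposition}

Together with Theorem~\ref{thm:curvature}, this gives our main result for regression.

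\begin{theorem}[Oracle inequality]\label{thm:rate}
Let Assumption~\ref{ass:model} hold. Suppose that $\Fcal_n$ has a subset of at most $e^H$ elements that is an $(L/n)$-net for $\|\cdot\|_\infty$. For every $\delta\in(0,1/2)$, with probability at least $1-\delta$,
\begin{equation}\label{eq:oracle}
d(\widehat f_n,f_0)\lesssim(s+L)\log n\,\sqrt{\frac{H+\log(1/\delta)}n}+\Bigl\{(s+L)\inf_{f\in\Fcal_n}\Delta_n(f)\Bigr\}^{1/2}.
\end{equation}
The suppressed constant does not depend on $n$, $d$, $P$, $\mu$ or $\Fcal_n$.
\end{theorem}

The last term vanishes when $f_0\in\Fcal_n$. The bound is then valid for every noise distribution, with sub-Gaussian dependence on $\delta$. We illustrate it with two classes.

\medskip\noindent\textbf{Linear models.} Suppose that $\xbf\in\RR^p$ has $\|\xbf\|\le1$. Let $\Fcal_n$ consist of the maps $x\mapsto\Bbf x$ with $\|\Bbf\|_{\rm F}\le b$, and let it contain $f_0(x)=\Bbf_0x$. We may take $L=2b$ and $H=dp\log(n+1)$, so that
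\[
\bigl\|(\widehat\Bbf_n-\Bbf_0)\Cov(\xbf)^{1/2}\bigr\|_{\rm F}\lesssim(s+b)\log n\,\sqrt{\frac{dp\log n+\log(1/\delta)}n}.
\]
The exponent of $n$ is $-1/2$ in every dimension. The bound of \citet{yang} for MCQR has exponent $-\min(1/4,1/d)$.

\medskip\noindent\textbf{Deep ReLU networks.} Fix $p$ and $d$, and let $\xbf\in[0,1]^p$. Let each coordinate of $f_0$ belong to a composition class of \citet{sh} with smoothness indices $\alpha_j\ge1$ and intrinsic dimensions $t_j$. Put $\gamma^\ast:=\min_j\alpha_j/t_j$ and $r_n:=n^{-\gamma^\ast/(2\gamma^\ast+1)}$. \citet[proof of Theorem~1 and Lemma~5]{sh} constructs uniformly bounded classes of sparse ReLU networks that approximate each coordinate to within $O(r_n)$ in the supremum norm and have $H=O(nr_n^2\log^3n)$. If $J<\infty$ in Theorem~\ref{thm:curvature}, then \eqref{eq:oracle} has order $r_n+\sqrt{\log(1/\delta)/n}$ up to logarithmic factors. This is the minimax rate under Gaussian noise, and it is attained here with no moment condition and no entropic regularisation. For an arbitrary $\mu$, adding independent standard Gaussian vectors to the responses gives $J\le1$ and hence the same rate.

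\section{Conclusion}\label{sec:conclusion}

Empirical OT ranks generate statistically equivalent blocks in every dimension and for every cost. As a result, expected assignment values are exact mixtures of population transport values, and OT prediction regions have the coverage law of univariate tolerance limits. For regression, these identities give a universal curvature bound and convergence rates whose exponents do not involve the response dimension.

The regression bounds have three limitations. They carry a factor $\log n$, so they do not give exact root-$n$ consistency or a limit distribution. They concern the criterion averaged over Gaussian reference samples, and not a single reference sample. Finally, their polynomial dependence on $d$ need not be optimal: for isotropic noise and an unrestricted linear model, both $s^2$ and $H$ grow linearly in $d$.

\appendix
\section*{Supplementary Material}

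\section{Proofs for Section~\ref{sec:exact}}

Given a vector $p\in\RR^n$, the \emph{demand set} of a row $c$ is $\argmax_k(c_k-p_k)$.

\begin{lemma}\label{lem:demand}
Let $p$ be the prices of $n-1$ rows, and let $S$ be a non-empty proper subset of $[n]$. At least $|S|$ of these rows have a demand set that meets $S$. At most $|S|-1$ have a demand set contained in $S$.
\end{lemma}

\begin{proof}
Let $\sigma$ be an optimal assignment that omits column $k$, and suppose $\sigma(i)=j$. We claim that row $i$ demands $j$. Take $l\ne j$ and an optimal assignment $\sigma'$ that omits $l$. Form a bipartite multigraph from the edges of $\sigma$ and $\sigma'$, replacing the edge $(i,j)$ of $\sigma$ by $(i,l)$. Columns $j$ and $k$ have degree one, and all other vertices have degree two. The graph is therefore a disjoint union of even cycles and one path of even length from $j$ to $k$. Colouring the edges alternately splits it into an assignment omitting $j$ and an assignment omitting $k$. Comparing total scores gives
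\[
-p_k-p_l-c^i_j+c^i_l\le-p_j-p_k .
\]
Thus $c^i_l-p_l\le c^i_j-p_j$, which proves the claim.

Now choose $k\notin S$. Then $\sigma$ assigns $|S|$ rows to $S$, and each of them demands its assigned column. This is the first assertion. Applied to the complement of $S$, it gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dirichlet}]
Fix $m\ge1$ and draw $N=n-1+m$ i.i.d.\ rows. For $G\subset[N]$ with $|G|=n-1$, let $p^G$ be the prices of the rows in $G$. A row outside $G$ is independent of $p^G$, and $\Lambda$ has no ties. So, almost surely, for every $G$ each row outside $G$ demands exactly one column at prices $p^G$. Let $a^G_k$ be the number of rows outside $G$ that demand $k$. Then $a^G$ is a vector of non-negative integers with sum $m$.

We show that $G\mapsto a^G$ is injective. Suppose that $a^G=a^{G'}=a$ and that $p^G-p^{G'}$ is not constant. Let $S$ be the set on which $p^G-p^{G'}$ is largest. If a row demands $k\in S$ at prices $p^G$, then $c_k-p^{G'}_k>c_l-p^{G'}_l$ for every $l\notin S$. Hence a row whose demand set meets $S$ at prices $p^G$ has its demand set inside $S$ at prices $p^{G'}$. By Lemma~\ref{lem:demand}, at least $\sum_{k\in S}a_k+|S|$ of the $N$ rows have the first property, and at most $\sum_{k\in S}a_k+|S|-1$ have the second. This is a contradiction.

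So $p^G-p^{G'}$ is constant, and the two price vectors give the same demand sets. By Lemma~\ref{lem:demand} with $|S|=1$, the set $G$ consists exactly of the rows that demand more than one column. Therefore $G=G'$.

There are $\binom N{n-1}$ sets $G$ and equally many vectors $a$. The map is thus a bijection, and $\sum_G\PP(a^G=a)=1$ for every $a$. By exchangeability, all terms of this sum are equal. Given the rows in $G=[n-1]$, the vector $a^G$ is multinomial with parameters $(m,\widehat w)$. It follows that
\[
\frac{m!}{\prod_ka_k!}\,\EE\prod_k\widehat w_k^{a_k}=\binom{n-1+m}{n-1}^{-1}.
\]
These are the mixed moments of $\Dir_n$, and they determine a law on the simplex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:identity}]
Suppose first that $\Lambda$ has no ties. Let $p$ be the prices of $C^1,\dots,C^{n-1}$, and let $\widehat k(c):=\argmax_k(c_k-p_k)$. Every optimal permutation has $\sigma(n)=\widehat k(C^n)$ almost surely. By symmetry, $\sigma$ is almost surely unique and the pairs $(C^i,\sigma(i))$ are identically distributed.

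Condition on $C^1,\dots,C^{n-1}$. Any coupling $(C,\kappa)$ of $\Lambda$ and $\widehat w$ satisfies
\[
\EE C_\kappa\le\EE\max_k(C_k-p_k)+\inner{\widehat w,p},
\]
with equality if and only if $\kappa=\widehat k(C)$ almost surely. So $(C^n,\sigma(n))$ conditionally follows the unique optimal coupling of $\Lambda$ and $\widehat w$. Since $\widehat w\sim\Dir_n$, we obtain the stated joint law and $n^{-1}\EE M=\EE C^n_{\sigma(n)}=\EE\Vcal(\Lambda,w)$.

For general $\Lambda$, add independent $N(0,\varepsilon^2)$ variables to all scores. This removes ties and changes each side of \eqref{eq:identity} by $O(\varepsilon)$. Let $\varepsilon\to0$. Finally, \eqref{eq:dual} is an infimum of affine functions of $\Lambda$, which gives concavity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coverage}]
The $\pi_j$ are the partial sums of a $\Dir_n$ vector, so they are uniform order statistics. Since $(j-1)/(n-1)\le j/n\le j/(n-1)$, the maximum of $|\pi_j-j/n|$ is at most the Kolmogorov statistic of the corresponding $n-1$ uniform variables. That statistic exceeds $t$ with probability at most $2e^{-2(n-1)t^2}$ \citep{massart}.
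\end{proof}

\section{Inequalities for Gaussian Semi-Discrete Transport}\label{app:gauss}

We use the theorem of \citet{prekopa}: integrating a log-concave function over some of its variables gives a log-concave function of the others. Arguments of this kind are central to the stability theory of OT \citep{dm}. Lemma~\ref{lem:stability} was prompted by the sharp stability theorem of \citet{openai} for uniform source measures, and we claim no priority for it.

Let $a_1,\dots,a_N$ be linearly independent vectors in a Euclidean space, and let $Z,Z'$ be independent standard Gaussian vectors in that space. For $\psi\in\RR^N$, define
\[
\varphi_\psi(z):=\max_i\{\inner{a_i,z}-\psi_i\},\qquad\Psi(\psi):=\EE\varphi_\psi(Z).
\]
Let $I$ and $I'$ be the maximising indices at $Z$ and $Z'$. Put $w_i:=\PP(I=i)$ and $b_i:=\EE(Z\mid I=i)$. The Gaussian vector $(\inner{a_i,Z})_i$ is non-degenerate, and a change of $\psi$ amounts to a translation of $Z$. Hence these quantities are smooth in $\psi$, each $w_i$ is positive, and $\nabla\Psi=-w$.

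\begin{lemma}\label{lem:poincare}
For all $\psi,u\in\RR^N$ and $K>0$,
\[
\EE\bigl[(u_I-u_{I'})^2\,\II\{|\varphi_\psi(Z)-\varphi_\psi(Z')|<K\}\bigr]\le8K\,u^\top\nabla^2\Psi(\psi)\,u.
\]
\end{lemma}

\begin{proof}
Write $\varphi:=\varphi_\psi(Z)$ and $\varphi':=\varphi_\psi(Z')$. Let $D$ be an interval of length $2K$, and set $h(y):=(2K)^{-1}\int_D(t-y)_+\,dt$. This function is non-increasing, and it is log-concave because it is a convolution of log-concave functions. The function $y\mapsto h(y)+y$ is convex and non-decreasing, with second derivative $\II_D/(2K)$.

Since $\varphi_{\psi+\tau u}(z)$ is jointly convex in $(\tau,z)$, Pr\'ekopa's theorem shows that the smooth positive function $\eta(\tau):=\EE h\{\varphi_{\psi+\tau u}(Z)\}$ is log-concave. Adding a constant to $u$ changes neither side of the lemma. We may therefore arrange that $\eta'(0)=-\EE\{h'(\varphi)u_I\}=0$, and then $\eta''(0)\le0$.

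For each $z$, the function $\tau\mapsto h\{\varphi_{\psi+\tau u}(z)\}+\varphi_{\psi+\tau u}(z)$ is convex. Fatou's lemma, applied to its second differences, gives
\[
u^\top\nabla^2\Psi(\psi)u\ge\eta''(0)+u^\top\nabla^2\Psi(\psi)u\ge\frac{\EE[u_I^2\,\II\{\varphi\in D\}]}{2K}.
\]
By independence,
\[
\EE[(u_I-u_{I'})^2\,\II\{\varphi,\varphi'\in D\}]\le2\PP(\varphi\in D)\,\EE[u_I^2\,\II\{\varphi\in D\}]\le4K\,\PP(\varphi\in D)\,u^\top\nabla^2\Psi(\psi)u.
\]
Sum the outer inequality over $D=[jK,(j+2)K)$, $j\in\mathbb Z$. These intervals cover the line twice, and any two points at distance less than $K$ lie together in one of them.
\end{proof}

In particular, $\nabla^2\Psi$ is positive definite modulo constant vectors. For $w$ in the open simplex, $\Psi(\psi)+\inner{w,\psi}$ is coercive modulo constants. It thus has a minimiser that is unique modulo constants and, by the implicit function theorem, smooth in $(w,a)$. The cells of this minimiser have probabilities $w$. Write $\varphi_{w,a}$ for the corresponding potential. By \eqref{eq:dual}, the minimum value is
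\[
V(w,a):=\MC\Bigl(\sum_iw_i\delta_{a_i},\,\text{law of }Z\Bigr).
\]
This last expression is defined and continuous for all probability vectors $w$ and all $a$. In the smooth case, the envelope theorem gives $\nabla_{a_i}V=w_ib_i$. It also gives $\partial_{\dot w}V=\inner{\psi,\dot w}$ for directions $\dot w$ with $\sum_i\dot w_i=0$. For $g=(g_1,\dots,g_N)$, write $\|g\|_w^2:=\sum_iw_i\|g_i\|^2$, and let $\partial_g$ denote differentiation in $a$ along $g$.

\begin{lemma}\label{lem:stability}
Let $w$ lie in the open simplex.
\begin{enumerate}[label=(\roman*)]
\item We have $\bigl|\partial_{\dot w}\partial_gV-\sum_i\dot w_i\inner{g_i,b_i}\bigr|\le\|g\|_w\bigl(\sum_i\dot w_i^2/w_i\bigr)^{1/2}$.
\item If the vectors $a_i+tg_i$ are linearly independent for each $t\in[0,1]$, then
\[
\Var\{\varphi_{w,a+g}(Z)-\varphi_{w,a}(Z)\}\le2\|g\|_w^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Move $\psi$ along a line $\psi+\tau u$, with $u$ chosen so that the cell probabilities have derivative $\dot w$ at $\tau=0$. Dots denote derivatives in $\tau$. Let $\lambda_i(\tau,y)$ be the logarithm of the probability that $Z+y$ lies in cell $i$. The pairs $(\tau,z)$ with $z$ in cell $i$ form a convex set, so $\lambda_i$ is concave by Pr\'ekopa's theorem. At $(0,0)$,
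\[
-\partial_\tau^2\lambda_i=\frac{\dot w_i^2}{w_i^2}-\frac{\ddot w_i}{w_i},\qquad
\partial_\tau\nabla_y\lambda_i=\dot b_i,\qquad
-\nabla_y^2\lambda_i=\mathrm{Id}-\Cov(Z\mid I=i)\preceq\mathrm{Id}.
\]
Because the Hessian is negative semi-definite, $\Cov(Z\mid I=i)\preceq\mathrm{Id}$ and $\|\dot b_i\|^2\le-\partial_\tau^2\lambda_i$. Since $\sum_i\ddot w_i=0$, we obtain
\[
\sum_iw_i\|\dot b_i\|^2\le\sum_i\dot w_i^2/w_i .
\]
Now $\partial_{\dot w}\partial_gV=\sum_i\dot w_i\inner{g_i,b_i}+\sum_iw_i\inner{g_i,\dot b_i}$, and the Cauchy--Schwarz inequality gives (i).

(ii) Hold $w$ fixed, and put $v_i:=\partial_g\psi_i-\inner{g_i,b_i}$. By the symmetry of mixed derivatives, the left-hand side of (i) equals $|\sum_i\dot w_iv_i|$. Taking $\dot w_i=w_i(v_i-\EE v_I)$ gives $\Var(v_I)\le\|g\|_w^2$. Almost surely,
\[
\partial_g\varphi_{w,a}(Z)=\inner{g_I,Z-b_I}-v_I .
\]
The two terms are uncorrelated, and the first has variance at most $\|g\|_w^2$. Integrate along $a+tg$ and apply Minkowski's inequality.
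\end{proof}

\section{Proof of Theorem~\ref{thm:curvature}}

Invariance follows from the rotational invariance of the $Z_k$. Let $g_i:=f_0(\xbf_i)-f(\xbf_i)-\EE\{f_0(\xbf)-f(\xbf)\}$. These vectors are i.i.d., centred and independent of the noise. They satisfy $\|g_i\|\le2L$ and $\EE\|g_i\|^2=v^2$, where $v:=d(f,f_0)$. Moreover, $\Delta_n(f)=\EE\{\ell_n(\xibf+g)-\ell_n(\xibf)\}$.

\medskip\noindent\textbf{Upper bounds.} For a unit vector $e$, we have $\EE\max_k\inner{e,Z_k}\le\sqrt{2\log n}$. Thus $\|\widehat T_i\|\le\sqrt{2\log n}$. As $(\widehat T_i/n)_i$ is a subgradient of $\ell_n$,
\begin{equation}\label{eq:lipschitz}
|\ell_n(a)-\ell_n(a')|\le\frac{\sqrt{2\log n}}n\sum_i\|a_i-a_i'\|.
\end{equation}
This gives the upper bound in \eqref{eq:curvature}. Convexity also gives $\Delta_n(f)\le\EE\inner{g_1,\widehat T_1(\xibf+g)}$. Replacing the first argument $\xibf_1+g_1$ by $\xibf_1$ makes this expectation zero. Under the $L^1$ condition, the replacement changes it by at most $J\sqrt{2\log n}\,\EE\|g_1\|^2$.

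\medskip\noindent\textbf{Step 1: Reduction.} We turn to the lower bound. After a translation, $\PP(\|\xibf\|\le s)\ge1/2$. Embedding $\RR^d$ in $\RR^d\times\RR^n$ does not change $\ell_n$. Replace $\xibf$ by $(\xibf\,\II\{\|\xibf\|\le1/\varepsilon\},\varepsilon U)$, where $U$ is independent and uniform on the unit ball of $\RR^n$. This increases $s$ by at most $\varepsilon$. By \eqref{eq:lipschitz} and bounded convergence, $\Delta_n(f)$ is recovered as $\varepsilon\to0$.

We may therefore assume that the noise is bounded, and that the last $n$ coordinates of any $n$ independent copies are almost surely linearly independent. All shifts and directions below lie in $\RR^d\times\{0\}$, so Section~\ref{app:gauss} applies to every configuration that occurs.

Let $\rho$ be the law of $g_1$, let $\mu_g$ be the law of $\xibf+g$ for a fixed vector $g$, and let $\bar\mu:=\int\mu_g\,\rho(dg)$. Write $F(\lambda)$ for the expectation of $\ell_n$ at an i.i.d.\ sample from $\lambda$. Then $F(\mu_g)=F(\mu)$ and $\Delta_n(f)=F(\bar\mu)-F(\mu)$. For fixed $g$, put
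\[
\lambda_\theta:=(1-\theta)\bar\mu+\theta\mu_g,\qquad q_g(\theta):=-\frac{d^2}{d\theta^2}F(\lambda_\theta).
\]
The function $q_g$ is non-negative by Theorem~\ref{thm:identity}. The first derivative of $F(\lambda_\theta)$ at $\theta=0$ is linear in $\mu_g-\bar\mu$, so its $\rho$-integral vanishes. Taylor's formula gives
\begin{equation}\label{eq:taylor}
\Delta_n(f)=\int B(g)\,\rho(dg),\qquad B(g):=\int_0^1(1-\theta)q_g(\theta)\,d\theta .
\end{equation}

\medskip\noindent\textbf{Step 2: A positive semi-definite form.} Fix $g$, $\theta$ and $Z_1,\dots,Z_n$. Identify a point $r$ with the row $(\inner{r,Z_k})_k$, and let $\omega$ consist of $n-2$ i.i.d.\ rows from $\lambda_\theta$. For finite signed measures $\alpha,\beta$ on rows, with total mass zero and bounded support, define
\[
\Qcal(\alpha,\beta):=-(n-1)\,\EE_\omega\iint M(\omega,c,c')\,\alpha(dc)\,\beta(dc').
\]
This symmetric bilinear form is positive semi-definite. To see this, let $\Lambda_\varepsilon$ be the mixture of $\lambda_\theta$ and the normalised measure $|\alpha|$, with weights $1-\varepsilon$ and $\varepsilon$. Then $\Lambda_\varepsilon+t\alpha$ is a probability measure for small $|t|$. By Theorem~\ref{thm:identity}, $n^{-1}\EE M$ is a concave polynomial in $t$ along this line. Its second derivative at $t=0$ tends to $-\Qcal(\alpha,\alpha)$ as $\varepsilon\to0$.

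From now on, $\alpha:=\mu_g-\bar\mu$. Averaging over the $Z_k$ gives $\EE\Qcal(\alpha,\alpha)=q_g(\theta)$.

\medskip\noindent\textbf{Step 3: A test functional.} Fix a unit vector $e$, and set $K:=4s+16L$ and $\kappa(z,z'):=\sgn\inner{e,z-z'}$. For $k\ne l$, let $c(k,l,y)$ be the auxiliary row with score $0$ in column $k$, score $y$ in column $l$, and score $-\infty$ elsewhere. We only evaluate $M$ with at most two such rows. For fixed $Z_1,\dots,Z_n$, the value $-\infty$ can therefore be replaced by a large negative number, and Step~2 applies. Define
\[
\beta:=\frac1{n(n-1)}\sum_{k\ne l}\kappa(Z_k,Z_l)\bigl\{\delta_{c(k,l,K)}-\delta_{c(k,l,-K)}\bigr\},\qquad
A_e(\lambda):=\EE\int M(a,c)\,\beta(dc),
\]
where $a$ consists of $n-1$ i.i.d.\ points from $\lambda$. Then $\frac d{d\theta}A_e(\lambda_\theta)=-\EE\Qcal(\alpha,\beta)$.

The row $c(k,l,y)$ takes one of the columns $k,l$ and leaves the other. Its effect is to merge them into one column, in which a point $r$ scores
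\begin{equation}\label{eq:merged}
\max\{\inner{r,Z_k}+y,\ \inner{r,Z_l}\}.
\end{equation}
Let $-\psi_i$ be the best total score for assigning the points of $a$ other than $a_i$ to $Z_3,\dots,Z_n$. Then $M(a,c(1,2,y))=\max\{\varphi_\psi(Z_1)+y,\varphi_\psi(Z_2)\}$. Given $a$, Theorem~\ref{thm:dirichlet} applied to the transposed array shows that the cells of $\varphi_\psi$ have $\Dir_{n-1}$ Gaussian probabilities. Since $(t+K)_+-(t-K)_+=K+\clip_K(t)$ and $\EE\kappa(Z,Z')=0$, we obtain
\begin{equation}\label{eq:A}
A_e(\lambda)=\EE\bigl[\kappa(Z,Z')\clip_K\{\varphi_{w,a}(Z)-\varphi_{w,a}(Z')\}\bigr],
\end{equation}
where $w\sim\Dir_{n-1}$, $a$, $Z$ and $Z'$ are independent.

\medskip\noindent\textbf{Step 4: The bound $\EE\Qcal(\beta,\beta)\le16K$.} Expand $\Qcal(\beta,\beta)$ as an average over two ordered pairs of columns. The pairs overlap in a fraction at most $4/n$ of the terms. Raising $y$ from $-K$ to $K$ in one row raises $M$ by an amount in $[0,2K]$, so each double difference is at most $2K$ in absolute value. The overlapping terms therefore contribute at most $8K$.

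For disjoint pairs, condition on $\omega=(a_1,\dots,a_N)$, where $N=n-2$. These points are assigned to $N-2$ ordinary columns and two merged columns. Regard a column as a vector in $\RR^N$. Let $\nu$ be the law of an ordinary column $(\inner{a_i,Z})_i$. Let $m_y$ be the merged column \eqref{eq:merged} built from $(Z,Z')$, and let $\nu_\pm$ be the laws of $m_{\pm K}$. Define the signed measure
\[
\zeta:=\EE\bigl[\kappa(Z,Z')(\delta_{m_K}-\delta_{m_{-K}})\bigr].
\]
For $|t|<\varepsilon<1/2$, the measure $\nu_t:=(1-2\varepsilon)\nu+\varepsilon(\nu_++\nu_-)+t\zeta$ is a probability measure, and $\nu_t\ge(1-2\varepsilon)\nu$.

Put $\Psi_t(\psi):=\int\max_i(c_i-\psi_i)\,\nu_t(dc)$. This function is smooth, because a change of $\psi$ amounts to translating the last $n$ coordinates of $Z$ and $Z'$, which leaves $\kappa$ unchanged. It is affine in $t$, with slope
\[
\Gamma(\psi)=\EE\bigl[\kappa(Z,Z')\clip_K\{\varphi_\psi(Z)-\varphi_\psi(Z')\}\bigr],
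\]
and $\nabla^2\Psi_t\succeq(1-2\varepsilon)\nabla^2\Psi$. For $u\in\RR^N$,
\[
\inner{\nabla\Gamma,u}=-\EE\bigl[\kappa(Z,Z')(u_I-u_{I'})\,\II\{|\varphi_\psi(Z)-\varphi_\psi(Z')|<K\}\bigr].
\]
Lemma~\ref{lem:poincare} gives $\inner{\nabla\Gamma,u}^2\le8K\,u^\top\nabla^2\Psi\,u$. For $w$ in the open simplex, differentiate \eqref{eq:dual} twice at its minimiser, working modulo constant vectors:
\[
\frac{d^2}{dt^2}\Vcal(\nu_t,w)=-\nabla\Gamma^\top(\nabla^2\Psi_t)^{-1}\nabla\Gamma\ge-\frac{8K}{1-2\varepsilon}.
\]
Hence $\Vcal(\nu_t,w)+4Kt^2/(1-2\varepsilon)$ is convex in $t$. Average over $w\sim\Dir_N$ and apply Theorem~\ref{thm:identity} to $N$ i.i.d.\ columns from $\nu_t$. Taking the second derivative at $t=0$ and letting $\varepsilon\to0$ gives
\[
(N-1)\,\EE\iint M(C^1,\dots,C^{N-2},c,c')\,\zeta(dc)\,\zeta(dc')\ge-8K,
\]
where the $C^j$ are i.i.d.\ from $\nu$. The expectation on the left is exactly the expected double difference of $M$, weighted by the two signs $\kappa$, for two disjoint pairs. Such terms form a fraction $(n-2)(n-3)/\{n(n-1)\}$ of the total, so they contribute at most $8K(n-2)/n$. This proves the bound. By the Cauchy--Schwarz inequality for $\Qcal$,
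\begin{equation}\label{eq:key}
\Bigl|\frac d{d\theta}A_e(\lambda_\theta)\Bigr|\le4\sqrt{Kq_g(\theta)}.
\end{equation}

\medskip\noindent\textbf{Step 5: The test functional detects translations.} Let $g\ne g'$ have norms at most $2L$, and take $e:=(g-g')/\|g-g'\|$. Draw $a$ from $\mu$, and put $X:=\varphi_{w,a}(Z)-\varphi_{w,a}(Z')$ and $Y:=Z-Z'$. Translating all points by $g$ adds $\inner{g,\cdot}$ to the potential, up to a constant. By \eqref{eq:A},
\[
A_e(\mu_g)-A_e(\mu_{g'})=\EE\bigl[\sgn\inner{e,Y}\bigl\{\clip_K(X+\inner{g,Y})-\clip_K(X+\inner{g',Y})\bigr\}\bigr].
\]
The integrand is non-negative. It equals $\|g-g'\|\,|\inner{e,Y}|$ when neither argument is clipped.

Call $a_i$ central if $\|a_i\|\le s$. The total weight of the central points has mean at least $1/2$. Hence $Z$ and $Z'$ both fall in cells of central points with probability at least $1/4$. On those cells, $\varphi_{w,a}$ equals the maximum over central points alone, which is an $s$-Lipschitz function. By the Gaussian Poincar\'e inequality, the difference of its values at $Z$ and $Z'$ has second moment at most $2s^2$. Chebyshev's inequality then gives $\PP(|X|\le4s)\ge1/4-1/8=1/8$.

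Each of the three events $|\inner{g,Y}|>16L$, $|\inner{g',Y}|>16L$ and $|\inner{e,Y}|<1/20$ has probability at most $1/32$. Therefore
\begin{equation}\label{eq:detect}
A_e(\mu_g)-A_e(\mu_{g'})\ge c_0\|g-g'\|,\qquad c_0:=1/640 .
\end{equation}

\medskip\noindent\textbf{Step 6: Conclusion.} Let $\eta\in(0,1)$. By \eqref{eq:key} and the Cauchy--Schwarz inequality,
\[
|A_e(\lambda_{1-\eta})-A_e(\bar\mu)|\le4\sqrt{K\log(1/\eta)B(g)}.
\]
A sample $a'$ from $\lambda_{1-\eta}$ is obtained from a sample $a_i=\xibf_i+g$ by replacing each $g$, independently with probability $\eta$, by a draw from $\rho$. Then $\EE\|a-a'\|_w^2=\eta(\|g\|^2+v^2)$. By \eqref{eq:A} and Lemma~\ref{lem:stability}(ii),
\[
|A_e(\mu_g)-A_e(\lambda_{1-\eta})|\le2\sqrt{\eta(\|g\|^2+v^2)}.
\]
Neither bound depends on $e$. Let $m(g)$ be their sum. Then \eqref{eq:detect} gives $c_0\|g-g'\|\le m(g)+m(g')$. Take $L^2(\rho\otimes\rho)$ norms and use \eqref{eq:taylor}:
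\[
\sqrt2\,c_0v\le8\sqrt{K\log(1/\eta)\Delta_n(f)}+4\sqrt{2\eta}\,v .
\]
Choosing $\sqrt\eta=c_0/8$ gives $v^2\lesssim K\Delta_n(f)$, which is the lower bound in \eqref{eq:curvature}.\qed

\section{Proofs for Section~\ref{sec:rates}}

The first lemma combines the sequential coupling of \citet{marton} with the lack of memory of the exponential distribution. For a weight vector $w$, the square root $\sqrt w$ is taken entrywise.

\begin{lemma}\label{lem:coupling}
Let $\Pi$ be the law of $(\xbf,\xibf)$, and let $\widetilde\Pi$ be a law on samples of size $n$ with $\KL(\widetilde\Pi\,\|\,\Pi^n)\le t$, where $t\ge1$. There is a random list of at most $2n$ points, carrying two probability vectors $w$ and $w'$, with the following properties. With weights $w$, it is a sample from $\Pi^n$ with independent $\Dir_n$ weights. With weights $w'$, it is a sample from $\widetilde\Pi$ with independent $\Dir_n$ weights. Finally,
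\[
\EE\|\sqrt w-\sqrt{w'}\|^2\lesssim\frac{t\log n}n .
\]
\end{lemma}

\begin{proof}
Consider first one observation, with laws $\Pi$ and $r\Pi$, where $r$ is a density. Attach an independent standard exponential weight to each. For $u\ge\max\{0,-\log r(x)\}$, place mass $\Pi(dx)e^{-u}du$ on the pair of weighted points $(x,u)$ and $(x,u+\log r(x))$. Call such pairs \emph{linked}. The two marginals of this measure are dominated by the required laws. Couple the remaining masses independently.

Give a pair with weights $E,E'$ the cost $(\sqrt E-\sqrt{E'})^2$ if it is linked, and $E+E'$ otherwise. With $b:=|\log r(x)|$, the expected cost is the $\Pi$-integral of
\[
(1\vee r)\int_0^\infty\bigl\{\sqrt u-\sqrt{(u-b)_+}\bigr\}^2e^{-u}\,du\le(1\vee r)\int_0^\infty\min(u,b^2/u)\,e^{-u}\,du .
\]
Splitting at $u=1/n$ bounds the last integral by $\min\{1,\,n^{-2}+b^2(1+\log n)\}$. Also,
\[
(1\vee r)\min(1,b^2)\le7(\sqrt r-1)^2,\qquad\int(\sqrt r-1)^2\,d\Pi\le\KL(r\Pi\,\|\,\Pi).
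\]
The expected cost is therefore at most $2n^{-2}+7(1+\log n)\KL(r\Pi\,\|\,\Pi)$.

Apply this construction successively for $i=1,\dots,n$, taking $r\Pi$ to be the conditional law of the $i$th observation under $\widetilde\Pi$ given its predecessors. Both weighted samples then have the required laws. By the chain rule for relative entropy, the total cost $D$ satisfies $\EE D\lesssim t\log n$.

List each linked pair as one point and each other pair as two points. Normalise the weights $E_i$ and $E_i'$ to obtain $w$ and $w'$. Before normalisation, the squared distance between the square-root weight vectors is $D$. Hence $\|\sqrt w-\sqrt{w'}\|^2\le\min\{2,\,4D/\sum_iE_i\}$. The result follows because $\PP(\sum_iE_i<n/2)\le4/n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:concentration}]
Let $g$ be the centred version of $f_0-f$, so that $\|g\|_\infty\le2L$ and $\EE\|g(\xbf)\|^2=v^2$ with $v=d(f,f_0)$. Take a list of at most $2n$ points $(\xbf_i,\xibf_i)$. Put $a_i:=\xibf_i$, $g_i:=g(\xbf_i)$ and $U(w):=V(w,a+g)-V(w,a)$. We claim that
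\begin{equation}\label{eq:hellinger}
|U(w)-U(w')|\lesssim\|\sqrt w-\sqrt{w'}\|\,\bigl\{\sqrt{\log n}\,(\|g\|_w+\|g\|_{w'})+L/n\bigr\}.
\end{equation}

By continuity, we may append small independent coordinates to the $a_i$, so that the vectors $a_i+\tau g_i$ are linearly independent for all $\tau$. We may also take $w$ and $w'$ in the open simplex. Jensen's inequality gives
\[
e^{\|b_i\|^2}\le\EE(e^{\inner{b_i,Z}}\mid I=i)\le e^{\|b_i\|^2/2}/w_i,
\]
so $\|b_i\|^2\le2\log(1/w_i)$. Moreover, $w_i\log(1/w_i)\le3w_i\log n+n^{-3}$. Integrating Lemma~\ref{lem:stability}(i) along $a+\tau g$ and using the Cauchy--Schwarz inequality, we find
\[
|\partial_{\dot w}U|\lesssim\Bigl(\sum_i\dot w_i^2/w_i\Bigr)^{1/2}\bigl\{\sqrt{\log n}\,\|g\|_w+L/n\bigr\}.
\]
The first factor is twice the speed of $\sqrt w$. Join $\sqrt w$ to $\sqrt{w'}$ by an arc of a great circle. Its length is at most $(\pi/2)\|\sqrt w-\sqrt{w'}\|$, and the weights along it are at most $2(w+w')$ entrywise. This proves \eqref{eq:hellinger}.

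Write $G:=\Lcal_n(f)-\Lcal_n(f_0)$. Let $\widetilde\Pi$ be $\Pi^n$ conditioned on an event of probability at least $e^{-t}$, so that $\KL(\widetilde\Pi\,\|\,\Pi^n)\le t$. Use the coupling of Lemma~\ref{lem:coupling}. By \eqref{eq:transposed}, $\EE U(w)=\Delta_n(f)$ and $\EE U(w')=\EE_{\widetilde\Pi}G$. We have $\EE\|g\|_w^2=v^2$. The variational formula for relative entropy gives
\[
\EE\|g\|_{w'}^2=\frac1n\,\EE_{\widetilde\Pi}\sum_{i=1}^n\|g(\xbf_i)\|^2\le\frac{4L^2}n\Bigl\{t+n\log\EE e^{\|g(\xbf)\|^2/(4L^2)}\Bigr\}\le\frac{4L^2t}n+2v^2 .
\]
By \eqref{eq:hellinger} and the Cauchy--Schwarz inequality, there is a numerical constant $C$ such that
\[
|\EE_{\widetilde\Pi}G-\Delta_n(f)|\le C\log n\,\bigl(v\sqrt{t/n}+Lt/n\bigr).
\]
The event on which $G-\Delta_n(f)$ exceeds the right-hand side must therefore have probability less than $e^{-t}$, since otherwise we could condition on it. The same holds for $\Delta_n(f)-G$.
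\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Put $S:=s+L$, $t:=H+\log(4/\delta)$ and $r:=\log n\,\sqrt{t/n}$. Choose $f^\ast\in\Fcal_n$ with $\Delta_n(f^\ast)\le\inf_f\Delta_n(f)+Sr^2$. With probability at least $1-\delta$, Proposition~\ref{prop:concentration} holds at $f^\ast$ and at every element of the net.

By \eqref{eq:curvature}, for every $\varepsilon>0$,
\[
r\,d(f,f_0)\le\varepsilon\Delta_n(f)+\frac{Sr^2}{4c\varepsilon}.
\]
Hence, at all these functions and for a numerical constant $C$,
\[
|\Lcal_n(f)-\Lcal_n(f_0)-\Delta_n(f)|\le\tfrac12\Delta_n(f)+CSr^2 .
\]
Let $\bar f$ be an element of the net within $L/n$ of $\widehat f_n$. By \eqref{eq:lipschitz} and the minimality of $\widehat f_n$, we have $\Lcal_n(\bar f)\le\Lcal_n(f^\ast)+\sqrt{2\log n}\,L/n$. It follows that $\Delta_n(\bar f)\lesssim\Delta_n(f^\ast)+Sr^2$. A second use of \eqref{eq:curvature} gives
\[
d(\bar f,f_0)^2\lesssim S\inf_{f\in\Fcal_n}\Delta_n(f)+S^2r^2 .
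\]
Since $d(\widehat f_n,\bar f)\le L/n$, this proves \eqref{eq:oracle}.
\end{proof}

\end{document}
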